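\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{qst}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\prism}{\mathbf{\Delta}}
\newcommand{\bprism}{\overline{\mathbf{\Delta}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\fil}{fil}
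\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{Crystallinity at perfectoid points and the $F$-smoothness of valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every valuation ring is $F$-smooth in the sense of Bhatt and Mathew. In mixed characteristic this was known for discrete valuation rings and for valuation rings over a perfectoid base. The proof is a degeneration argument. Modulo $p$ and a factor of $v_1$, the fiber of Nygaard-filtered prismatic cohomology at a perfectoid point is controlled by the Frobenius neighborhood of that point. When this neighborhood is nilpotent, the ring can be traded for its normal cone. For valuation rings of finite transcendence degree we obtain nilpotence by counting. As an application, we identify the syntomic complexes of smooth schemes over any valuation ring of mixed characteristic in terms of the generic fiber. As a second application, we remove the hypothesis on valuation rings from the work of Bachmann, Elmanto and Morrow on cdh-local motivic cohomology.
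\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Local uniformization predicts that a valuation ring is a filtered colimit of regular rings. The prediction is open in positive and mixed characteristic, but some of its cohomological consequences can be attacked directly. These matter because henselian valuation rings are the points of the cdh topology, so a statement about them gives information about all schemes. For $p$-adic cohomology theories, the relevant consequence of regularity is the notion of $F$-smoothness due to Bhatt and Mathew \cite{BM}.

We do three things in this paper.
\begin{enumerate}
\item We prove a crystallinity theorem for the fiber of prismatic cohomology at a perfectoid point. It gives a criterion for $F$-smoothness that needs neither a noetherian hypothesis nor a perfectoid base.
\item We verify the criterion for valuation rings of mixed characteristic and finite transcendence degree, and conclude that all valuation rings are $F$-smooth.
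\item We record what follows for syntomic, \'etale and motivic cohomology.
\end{enumerate}

\subsection{$F$-smoothness of valuation rings}

Fix a prime $p$. A ring $R$ is \emph{$p$-quasisyntomic} if it has bounded $p$-power torsion and its cotangent complex $L_R=L_{R/\Z}$ has $p$-complete Tor-amplitude in $[-1,0]$. We write $\prism_R\{i\}$ and $\bprism_R\{i\}$ for absolute prismatic and Hodge--Tate cohomology, and $\N^{\geq j}$ and $\N^j$ for the Nygaard filtration and its graded pieces.

\begin{dfn}[{\cite[Definition 4.1]{BM}}]\label{dfn:Fsmooth}
A $p$-quasisyntomic ring $R$ is \emph{$F$-smooth} if the following hold for all $i\in\Z$:
\begin{enumerate}
\item the fiber of the divided Frobenius $\varphi_i:\N^i\prism_R\to\bprism_R\{i\}$ has $p$-complete Tor-amplitude in degrees $\geq i+2$;
\item the Nygaard filtration on $\prism_R\{i\}$ is complete.
\end{enumerate}
\end{dfn}

Regular noetherian rings are $F$-smooth, and the property passes to filtered colimits \cite[Section 4]{BM}. Valuation rings have therefore been conjectured to be $F$-smooth; see \cite{BouisMot,BEM}. Our main result confirms this.

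\begin{thm}\label{thm:main}
Every valuation ring is $F$-smooth. Consequently, so is every smooth algebra over a valuation ring.
\end{thm}

\begin{rmk}
There is no restriction on the rank, the value group, the residue field or the defect, and $p=2$ is allowed.
\end{rmk}

\subsection{Crystallinity at a perfectoid point}

Hahn, Levy and Senger showed that Nygaard-filtered prismatic cohomology modulo $(p,v_1)$ depends only on $R/p^2$, a phenomenon they call crystallinity \cite[Theorem 1.1]{HLS}. The cause is that Frobenius contracts, so the reduced theory sees only a fixed infinitesimal neighborhood of the special fiber. They use this to replace $\Z/p^n$ by a graded ring whose cohomology can be computed.

We make the same kind of replacement, using the ideal of a point in place of the ideal $(p)$.

\begin{dfn}\label{dfn:point}
Let $R$ be a $p$-torsion free ring. A \emph{flat perfectoid point} of $R$ is a map $R\to P$ to a $p$-torsion free perfectoid ring such that
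\begin{enumerate}
\item $R/p\to P/p$ is faithfully flat, and
\item the $p$-completion $E$ of $L_{P/R}[-1]$ is a flat $P$-module.
\end{enumerate}
Its \emph{normal cone} is the augmented $P$-algebra $S=\Sym_P(E)$. Its \emph{Frobenius neighborhood} is the ring
\[T=R/p\otimes_{F,\,R/p}P/p,\]
where $F$ is the Frobenius of $R/p$, so that $r^p\otimes y=1\otimes ry$. Let $J\subset T$ be the kernel of the map $T\to P/p$ given by $r\otimes y\mapsto ry^p$. The point has \emph{finite order} if $J$ is nilpotent.
\end{dfn}

Each condition of Definition~\ref{dfn:Fsmooth} is governed by a family of complexes of $R/p$-modules. Following \cite{HLS}, factor $v_1=a\mu$, where $a$ is the transition map of the Nygaard filtration. Set
\[Q_i(R)=\cofib(\varphi_i)/p,\qquad C^j_i(R)=\N^{\geq j}\prism_R\{i\}/(p,\mu).\]
Details are in Section~\ref{sec:nygaard}.

\begin{thm}\label{thm:crys}
Let $R\to P$ be a flat perfectoid point of finite order, with normal cone $S$. Let $\cF$ be one of the functors $Q_i$ or $C^j_i$. Then $\cF(R)\otimes_RP$ has an exhaustive decreasing filtration $\fil^w$, indexed by $w\in p^{-1}\Z$, such that:
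\begin{enumerate}
\item the associated graded is $\cF(S)\otimes_SP$;
\item for each $n$, the complex $\fil^w$ lies in cohomological degrees $\geq n$ for all $w\gg0$.
\end{enumerate}
\end{thm}

So in any bounded range of degrees, only finitely many steps of the degeneration to the normal cone are seen. The normal cone is a filtered colimit of polynomial rings over $P$, whose prismatic cohomology is well understood. This gives the following criterion.

\begin{cor}\label{cor:criterion}
A $p$-torsion free, $p$-quasisyntomic ring that admits a flat perfectoid point of finite order is $F$-smooth.
\end{cor}

For a valuation ring of mixed characteristic, the completed valuation ring of an algebraic closure is a flat perfectoid point. This follows quickly from a theorem of Gabber and Ramero. What remains is to bound its order.

\begin{thm}\label{thm:order}
Let $V$ be a $p$-adically separated valuation ring containing $\Z_p$, whose fraction field is finitely generated over $\Q_p$ of transcendence degree $d$. Then $V$ has a flat perfectoid point for which $J^N=0$, where
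\[N=2p^{d+1}(p-1)+2p+1.\]
\end{thm}

\begin{rmk}
The bound does not depend on the valuation. Its proof is a pigeonhole argument in spaces of polynomials. In particular, we never analyze defect extensions or construct a model of $V$.
\end{rmk}

\subsection{Applications to \'etale and motivic cohomology}

Combining Theorem~\ref{thm:main} with theorems from the literature that assume $F$-smoothness gives three consequences.

\begin{cor}\label{cor:etale}
Let $X$ be a smooth scheme over a $p$-torsion free valuation ring, and let $\jmath:X[1/p]\to X$ be the inclusion. For $i\geq0$ and $n\geq1$, the comparison map of \'etale complexes
\[\Z/p^n(i)_X\to R\jmath_*\mu_{p^n}^{\otimes i}\]
is an isomorphism on $\mathcal H^m$ for $m<i$. On $\mathcal H^i$ it is injective, and its image is generated by symbols of units of $\mathcal O_X$.
\end{cor}

Let $\Z(i)^{\mathrm{cdh}}$ denote cdh-local motivic cohomology. It is the cdh sheafification of the left Kan extension of motivic cohomology from smooth $\Z$-schemes.

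\begin{cor}\label{cor:cdh}
On all qcqs schemes, $\Z(i)^{\mathrm{cdh}}$ is $\mathbb A^1$-invariant and agrees with the $\mathbb A^1$-invariant motivic cohomology of \cite{BEM}.
\end{cor}

\begin{cor}\label{cor:HLS}
Suppose $p+c\geq5$. Let $X$ be an affine $p$-adic formal scheme that is smooth over a $p$-complete valuation ring of mixed characteristic. Then the mod $p^c$ syntomic cohomology ring of $X$, and the mod $p^c$ \'etale cohomology ring of its generic fiber, are functorially determined by $X_{p^{3c}=0}$.
\end{cor}

\subsection{Comparison with earlier work}

To our knowledge, Theorem~\ref{thm:main} was previously known in the following cases.
\begin{itemize}
\item Valuation rings of characteristic $p$. Here $F$-smoothness is equivalent to Cartier smoothness \cite[Section 4]{BM}, in the sense of Kelly and Morrow \cite{KM}. Flatness of the cotangent complex is due to Gabber and Ramero \cite{GR}, and the Cartier isomorphism to Gabber \cite[Appendix]{KST}.
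\item Discrete valuation rings \cite{BM}, and more generally those known to be filtered colimits of regular rings, for instance by resolution in dimension three \cite{CP}.
\item Valuation rings extending a perfectoid valuation ring, by Bouis \cite{Bouis}.
\end{itemize}
Bouis's theorem is the closest to ours. It proceeds through a Cartier isomorphism relative to the perfectoid base. Over $\Z_p$ the relative cotangent complex is not flat, already for ramified discrete valuation rings, so that approach does not apply. We use a perfectoid ring that lies over $V$ instead of one that lies under it.

Several ingredients are borrowed. We use the class $\mu$ as in \cite{HLS}. The passage to a finite neighborhood and then to a graded ring resembles theirs, although their factorization theorem itself is needed only for Corollary~\ref{cor:HLS}. Degenerating a ring to its associated graded in order to prove a Segal conjecture appears in \cite{BM} for regular rings and in \cite{HW} for ring spectra. Prismatic cohomology of filtered rings is developed in \cite{AKN}; we construct the small part we need by hand. That a flat perfectoid cover is a form of regularity is the theorem of Bhatt, Iyengar and Ma \cite{BIM}. The counting argument is a version of Siegel's lemma, and it takes the place of Gabber's analysis of purely inseparable extensions. The new points are Theorems~\ref{thm:crys} and~\ref{thm:order}.

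\subsection{Questions}

Our proof of the first condition of Definition~\ref{dfn:Fsmooth} does not use that the point has finite order. Our proof of the second does.

\begin{qst}
Is there a $p$-quasisyntomic ring with a flat perfectoid point that is not $F$-smooth?
\end{qst}

In the other direction, one can hope for a non-noetherian version of \cite{BIM}.

\begin{qst}
Does every $p$-torsion free $F$-smooth local ring have a $p$-completely faithfully flat perfectoid algebra?
\end{qst}

\subsection{Outline}

Section~\ref{sec:nygaard} reduces $F$-smoothness to two estimates and checks them for the normal cone. Section~\ref{sec:crys} proves Theorem~\ref{thm:crys} and Corollary~\ref{cor:criterion}. Section~\ref{sec:val} proves Theorems~\ref{thm:order} and~\ref{thm:main}. The remaining corollaries are deduced in Section~\ref{sec:cons}.

We index complexes cohomologically. Tensor products, exterior powers and quotients by $p$ are derived. A complex over a ring has \emph{Tor-amplitude $\geq n$} if its tensor product with every discrete module lies in $\D^{\geq n}$.

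\section{Nygaard-filtered prismatic cohomology modulo $(p,\mu)$}\label{sec:nygaard}

\subsection{Background}

\begin{rec}\label{rec:BL}
We use the following facts from \cite[Sections 4 and 5]{BL}. Let $R$ be an animated ring.
\begin{enumerate}
\item The complex $\prism_R\{i\}$ is complete for $p$ and for the Hodge--Tate filtration $I^n\prism_R\{i\}$, and its quotient by $I$ is $\bprism_R\{i\}$. We have $\N^{\geq j}\prism_R\{i\}=\prism_R\{i\}$ for $j\leq0$.
\item The graded piece $\N^j\prism_R$ does not depend on the twist $i$, and $\N^0\prism_R$ is the $p$-completion of $R$. The map $\varphi_0$ makes $\bprism_R$ an $R$-algebra, and each $\varphi_i$ is $R$-linear.
\item All of these complexes satisfy quasisyntomic descent. The functors $\N^j\prism_R/p$ and $\bprism_R\{i\}/p$ commute with sifted colimits.
\item The diffracted Hodge complex $\Omega^{D}_R$ has a $p$-completely exhaustive increasing filtration $\Fil_b$, whose graded pieces are the $p$-completions of $\wedge^bL_R[-b]$. Its Sen operator $\Theta$ preserves this filtration. There are natural $R$-linear identifications
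\[\bprism_R\{i\}\simeq\fib\bigl(\Omega^D_R\xrightarrow{\Theta+i}\Omega^D_R\bigr),\qquad
\N^j\prism_R\simeq\fib\bigl(\Fil_j\xrightarrow{\Theta+j}\Fil_{j-1}\bigr).\]
\end{enumerate}
\end{rec}

\begin{dfn}
A \emph{linear functor} assigns to each animated ring $R$ an object $\cF(R)\in\D(R/p)$, functorially in $R$ and compatibly with sifted colimits. Maps of linear functors are required to be $R/p$-linear. We write $F_*\cF$ for the restriction of scalars of $\cF$ along the Frobenius of $R/p$, and we set
\[\Omega^b(R)=\wedge^bL_R/p.\]
\end{dfn}

\begin{cnstr}
Modulo $p$, the Hodge--Tate ideal $I$ is isomorphic to $\prism\{1-p\}$. Under this isomorphism, the inclusion of $I$ lifts to a class
\[\mu\in H^0(\N^{\geq p}\prism_\Z\{p-1\}/p);\]
see \cite[Section 2]{BM} or \cite[Section 3.1]{HLS}. Over a perfectoid ring $P$, let $\xi$ generate $\N^{\geq1}\prism_P$. Then $I=(\varphi(\xi))$, and $\mu$ is a unit multiple of $\xi^p$ after trivializing the twist. Define
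\begin{align*}
C^j_i(R)&=\cofib\bigl(\N^{\geq j-p}\prism_R\{i-p+1\}/p\xrightarrow{\ \mu\ }\N^{\geq j}\prism_R\{i\}/p\bigr),\\
K^j(R)&=\cofib\bigl(\N^{j-p}\prism_R/p\xrightarrow{\ \mu\ }\N^j\prism_R/p\bigr),\\
Q_i(R)&=\cofib\bigl(\N^i\prism_R/p\xrightarrow{\ \varphi_i\ }\bprism_R\{i\}/p\bigr).
\end{align*}
\end{cnstr}

The functors $K^j$ and $Q_i$ are visibly linear. The next lemma makes $C^j_i$ linear too. The Frobenius twist in its part (3) is the source of the contraction that we will exploit.

\begin{lem}\label{lem:built}
The following hold in the category of linear functors.
\begin{enumerate}
\item Both $\N^j\prism/p$ and $K^j$ are finite iterated extensions of shifts of the $\Omega^b$ with $b\leq j$.
\item The functor $\bprism\{i\}/p$ has an exhaustive increasing filtration whose $b$th graded piece is an extension of $\Omega^b[-b]$ by $\Omega^b[-b-1]$.
\item The $C^j_i$ form a tower of linear functors, with $C^j_i=\bprism\{i\}/p$ for $j\leq0$ and
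\[\cofib(C^{j+1}_i\to C^j_i)\simeq F_*K^j.\]
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from Recollection~\ref{rec:BL}(4).

If module structures are ignored, the formulas in (3) hold by definition. They show that $C^j_i$ commutes with sifted colimits. By left Kan extension from polynomial rings and quasisyntomic descent, it now suffices to construct the module structures naturally for $p$-torsion free quasiregular semiperfectoid $R$.

For such $R$, the ring $\bprism_R$ is discrete, and $\N^j\prism_R$ is the $j$th step of its conjugate filtration, whose graded pieces are $p$-completely flat over $R$ \cite[Theorems 12.2 and 15.2]{BS}. Hence $\xi$ is a nonzerodivisor on $\prism_R/p$, the module $\N^{\geq j}\prism_R/p$ embeds in $\prism_R/p$, and $\mu$ is injective on graded pieces. So $C^j_i(R)$ and $K^j(R)$ are discrete. Up to twist,
\[C^j_i(R)=(\N^{\geq j}\prism_R/p)\big/\xi^p(\N^{\geq j-p}\prism_R/p).\]
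This is killed by $I\equiv(\xi^p)$. It is therefore a module over $\bprism_R/p$, and hence over $R/p$.

On $K^j(R)$, the action of $\bprism_R/p$ factors through the projection to $\N^0\prism_R/p=R/p$. The structure map $\varphi_0:R\to\bprism_R$ is induced by the Frobenius of $\prism_R$. So the composite $R/p\to\bprism_R/p\to R/p$ is the Frobenius of $R/p$, as claimed.
\end{proof}

\subsection{Two estimates}

\begin{dfn}\label{dfn:estimates}
A $p$-torsion free ring $R$ \emph{satisfies the estimates} if, for all $i$ and $j$:
\begin{enumerate}
\item[(E1)] $Q_i(R)$ has Tor-amplitude $\geq i+1$ over $R/p$;
\item[(E2)] $C^j_i(R)$ lies in $\D^{\geq j-p+1}$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:estimates}
The estimates are unchanged by $p$-completion and pass to filtered colimits. A $p$-quasisyntomic ring that satisfies them is $F$-smooth.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:built}, the functors $Q_i$ and $C^j_i$ invert maps that are isomorphisms modulo $p$. They also commute with filtered colimits. This proves the first sentence.

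Condition (E1) restates Definition~\ref{dfn:Fsmooth}(1). For Definition~\ref{dfn:Fsmooth}(2), it is enough to show that
\[D_i=\lim_j\N^{\geq j}\prism_R\{i\}/p\]
vanishes. By (E2) we have $\lim_jC^j_i(R)=0$, so $\mu:D_{i-p+1}\to D_i$ is an equivalence for every $i$. Therefore
\[D_i\simeq\lim_nD_{i-n(p-1)}\simeq\lim_j\lim_n\N^{\geq j}\prism_R\{i-n(p-1)\}/p,\]
where the inner transition maps are $\mu$ followed by $\N^{\geq j+p}\to\N^{\geq j}$.

For $j=0$ the inner limit vanishes, by completeness of the Hodge--Tate filtration. The corresponding tower for $\prism_R/\N^{\geq j}\prism_R$ is pro-zero, since $\mu$ raises the Nygaard filtration by $p$. Thus the inner limit vanishes for every $j$.
\end{proof}

\subsection{The estimates for the normal cone}

\begin{lem}\label{lem:cone}
Let $P$ be a $p$-torsion free perfectoid ring, $E$ a flat $P$-module, and $S=\Sym_P(E)$. Then:
\begin{enumerate}
\item $F_*(S/p)\otimes_SP$ is discrete;
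\item $Q_i(S)\otimes_SP$ has Tor-amplitude $\geq i+1$ over $P/p$;
\item $C^j_i(S)\otimes_SP$ lies in $\D^{\geq j-p+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lazard's theorem we may assume that $S=P[x_1,\dots,x_n]$. Then
\[F_*(S/p)\otimes_SP=(P/p)[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p),\]
which gives (1).

The absolute prismatic cohomology of $S$ agrees with its prismatic cohomology relative to $W(P^\flat)$ \cite[Theorem 5.6.2]{BL}. By \cite[Theorems 6.3, 15.2 and 15.3]{BS}, its Nygaard filtration is complete, $H^b(\bprism_S\{j\}/p)$ is isomorphic to $\Omega^b_{S/P}/p$, and $\varphi_j$ identifies $\N^j\prism_S$ with $\tau^{\leq j}\bprism_S\{j\}$. So $Q_i(S)$ is a finite extension of the complexes $\Omega^b_{S/P}/p[-b]$ with $b>i$. This gives (2).

Since $\mu$ is a unit multiple of $\xi^p$, it acts on graded pieces as the natural map $\tau^{\leq j-p}\to\tau^{\leq j}$. So $K^j(S)$ is a finite extension of the $\Omega^b_{S/P}/p[-b]$ with $j-p<b\leq j$. In particular, it has Tor-amplitude $\geq j-p+1$, and it vanishes for $j\geq n+p$. By completeness, $C^j_i(S)$ also vanishes for $j\geq n+p$.

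Thus each $C^j_i(S)$ is a finite extension of the $F_*K^{j'}(S)$ with $j'\geq j$. Finally,
\[F_*K^{j'}(S)\otimes_SP\simeq K^{j'}(S)\otimes_{S/p}\bigl(F_*(S/p)\otimes_SP\bigr)\]
lies in $\D^{\geq j'-p+1}$ by (1). This gives (3).
\end{proof}

\section{Crystallinity at a perfectoid point}\label{sec:crys}

In this section $R\to P$ is a flat perfectoid point, and $E$, $S$, $T$ and $J$ are as in Definition~\ref{dfn:point}. We first construct the filtration of Theorem~\ref{thm:crys}, which is formal, and then prove that it converges.

\subsection{Perfect base change}

We say that a ring $\Lambda$ is \emph{perfect mod $p$} if it is $p$-torsion free and $\Lambda/p$ is perfect. Examples are $\Z$, $W(P^\flat)$, $\Z[t^{1/p^\infty}]$, $\Z[s^{\pm1/p^\infty}]$, and their tensor products.

\begin{dfn}
A linear functor is \emph{built from forms} if it belongs to the smallest class that contains all $\Omega^b$ and $F_*\Omega^b$ and is closed under shifts and colimits.
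\end{dfn}

All the functors in Lemma~\ref{lem:built}, as well as $Q_i$, are built from forms. Every such functor inverts maps of rings that are equivalences modulo $p$.

\begin{lem}\label{lem:basechange}
Let $\cF$ be built from forms, let $\Lambda\to\Lambda'$ be a map of rings that are perfect mod $p$, and let $A$ be an animated $\Lambda$-algebra. Then the natural map
\[\cF(A)\otimes_\Lambda\Lambda'\to\cF(A\otimes_\Lambda\Lambda')\]
is an equivalence.
\end{lem}

\begin{proof}
The conclusion is preserved by shifts and colimits of functors. Since $L_\Lambda/p=0$, we have $L_A/p=L_{A/\Lambda}/p$, and likewise over $\Lambda'$. This proves the claim for $\Omega^b$. It follows for $F_*\Omega^b$ because Frobenius is invertible on $\Lambda/p$ and on $\Lambda'/p$.
\end{proof}

\subsection{Deformation to the normal cone}

Put $B=R\otimes_\Z W(P^\flat)$. Fontaine's map makes $B\to P$ surjective. Since $L_{B/R}/p=0$, the connective complex $E'=L_{P/B}[-1]$ has $p$-completion $E$. For $\cF$ built from forms, Lemma~\ref{lem:basechange} gives
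\begin{equation}\label{eq:BR}
\cF(B)\otimes_BP\simeq\cF(R)\otimes_RP.
\end{equation}

\begin{cnstr}\label{cnstr:rees}
Surjections of animated rings are freely generated under sifted colimits by the projections $\Z[X,Y]\to\Z[Y]$, where $X$ and $Y$ are finite sets of variables \cite[Section 3]{Mao}. To such a projection we attach its extended Rees algebra $\Z[t,X/t,Y]$, with $t$ in weight $-1$ and $X/t$ in weight $1$.

Extending by sifted colimits and evaluating on $B\to P$ gives a $\Z$-graded animated $\Z[t]$-algebra $\cR_0$. It has the following properties, each of which can be checked on the generators.
\begin{enumerate}
\item $\cR_0/(t-1)\simeq B$, and $\cR_0/t$ is the derived symmetric algebra $\Sym_P(E')$.
\item There is a graded surjection $\cR_0\to P[t]$, and $L_{P[t]/\cR_0}[-1]\simeq E'\otimes_PP[t]$ with $E'$ in weight $1$.
\item The elements of weight $1$ generate $\pi_0\cR_0$ as a $B[t]$-algebra, and they generate the kernel of $\pi_0\cR_0\to P[t]$ as an ideal.
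\end{enumerate}
To avoid relative prismatic cohomology, we make the parameter perfect. Set
\[\Lambda=\Z[t^{1/p^\infty}],\qquad\cR=\cR_0\otimes_{\Z[t]}\Lambda,\]
both graded by $\Z[1/p]$.
\end{cnstr}

\begin{cnstr}\label{cnstr:fil}
Let $\cF$ be built from forms. The grading on $\cR$ is encoded by the cosimplicial ring $\cR\otimes H^{\otimes\bullet}$, where $H=\Z[s^{\pm1/p^\infty}]$. Its structure maps are base changes of those of $\Lambda\otimes H^{\otimes\bullet}$, whose terms are perfect mod $p$. By Lemma~\ref{lem:basechange}, applying $\cF$ gives a Cartesian cosimplicial module. In other words, $\cF(\cR)$ is a $\Z[1/p]$-graded $\cR/p$-module. Define
\[\widetilde\cF=\cF(\cR)\otimes_\cR(P\otimes\Lambda).\]

This construction is exact and preserves colimits in $\cF$. For $\cF=\Omega^b$ it uses the usual grading on $\wedge^bL_{\cR/\Lambda}/p$. Replacing $\cF$ by $F_*\cF$ divides the weights of $\cF(\cR)$ by $p$.

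We view $\widetilde\cF$ as a complex of $P/p$-modules filtered by $\Z[1/p]$. The step $\fil^w$ is the piece of weight $w$, and the transition maps are powers of $t$.
\end{cnstr}

Consider the two maps $\Lambda\to\Z$ that send all $t^{1/p^k}$ to $1$, respectively to $0$. The map $\Sym_P(E')\to S$ is an equivalence modulo $p$. So Lemma~\ref{lem:basechange} and \eqref{eq:BR} give
\begin{equation}\label{eq:fibers}
\widetilde\cF|_{t=1}\simeq\cF(R)\otimes_RP,\qquad\widetilde\cF|_{t=0}\simeq\cF(S)\otimes_SP.
\end{equation}
The first of these is the colimit of the filtration. For a densely indexed filtration the second need not detect much, which explains the first half of the next definition.

\begin{dfn}
A graded $\F_p[t^{1/p^\infty}]$-complex $M$ is \emph{stepwise} if it is extended from a $p^{-1}\Z$-graded $\F_p[t^{1/p}]$-complex. It is \emph{convergent} if it is stepwise and, for each $n$, we have $\fil^wM\in\D^{\geq n}$ for $w\gg0$.
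\end{dfn}

Being stepwise means that $\fil^{\lceil pw\rceil/p}M\to\fil^wM$ is an equivalence for all $w$. So stepwise complexes are closed under shifts and colimits, and convergent complexes are closed under shifts and cofibers. If $M$ is stepwise, then $M|_{t=0}$ is the direct sum over $w\in p^{-1}\Z$ of
\[\gr^wM=\cofib(\fil^{w+1/p}M\to\fil^wM).\]

\begin{lem}\label{lem:convergent}
If $M$ is convergent and $M|_{t=0}\in\D^{\geq n}$, then $M|_{t=1}\in\D^{\geq n}$.
\end{lem}

\begin{proof}
Choose $w_0\in p^{-1}\Z$ with $\fil^{w_0}M\in\D^{\geq n}$. For $w\leq w_0$, the complex $\fil^wM$ is a finite extension of $\fil^{w_0}M$ and graded pieces, so it lies in $\D^{\geq n}$. Now take the colimit over $w$.
\end{proof}

\subsection{Convergence for differential forms}

\begin{lem}\label{lem:forms}
Let $M$ be a discrete $P/p$-module. Then $\widetilde{\Omega^b}[-b]\otimes_{P/p}M$ is stepwise. Its piece $\fil^w$ lies in degrees $\geq w$, and vanishes for $w>b$.
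\end{lem}

\begin{proof}
The complex $\widetilde{\Omega^b}$ is extended from $\wedge^b\mathcal L$, where
\[\mathcal L=L_{\cR_0/\Z[t]}\otimes_{\cR_0}(P/p)[t].\]
Since $P$ is perfectoid, $L_P/p\simeq P/p[1]$ \cite[Proposition 4.19]{BMS2}. By Construction~\ref{cnstr:rees}(2), the transitivity triangle takes the form
\[(E/p)[t]\to\mathcal L\to(P/p)[t][1].\]
The first term is generated in weight $1$, and the last in weight $0$.

We have $\wedge^k(P/p[1])\simeq P/p[k]$. Hence $\wedge^b\mathcal L[-b]$ is a finite extension of the complexes $\wedge^c(E/p)[t][-c]$ for $0\leq c\leq b$, the $c$th being generated in weight $c$. The module $\wedge^c(E/p)$ is flat. So after tensoring with $M$, the $c$th complex sits in degree $c$, and it contributes to $\fil^w$ only when $w\leq c$.
\end{proof}

The hypothesis of finite order enters only through the next lemma.

\begin{lem}\label{lem:frobforms}
If $J$ is nilpotent, then $\widetilde{F_*\Omega^b}$ is stepwise, and its piece $\fil^w$ vanishes for $w\gg0$.
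\end{lem}

\begin{proof}
Let $\cR_0'=\cR_0/p\otimes_{\F_p[t],F}\F_p[t]$, and let $\cR_0'\to\cR_0/p$ be the relative Frobenius. It is a graded map once the weights of the first factor of $\cR'_0$ are multiplied by $p$. Define the $\Z$-graded animated ring
\[\cT=\cR_0/p\otimes_{\cR_0'}(P/p)[t].\]
After its weights are multiplied by $p$, the complex $\widetilde{F_*\Omega^b}$ is extended from the $\Z$-graded $\F_p[t]$-complex
\begin{equation}\label{eq:LT}
\wedge^bL_{\cR_0/\Z[t]}\otimes_{\cR_0}\cT.
\end{equation}
In particular it is stepwise. We must show that \eqref{eq:LT} vanishes in large weights.

We first identify $\cT$. By \eqref{eq:fibers} for $F_*\Omega^0$, we have
\[\cT/(t-1)\simeq T,\qquad\cT/t\simeq F_*(S/p)\otimes_SP.\]
The first ring is discrete because $R/p\to P/p$ is flat. The second is discrete by Lemma~\ref{lem:cone}(1), and it lies in weights $\geq0$.

So each $\fil^w\cT$ is a connective complex with a map to the discrete ring $T$ whose cofiber is discrete. It follows that $\fil^w\cT$ is an ideal of $T$. The map to $T/\fil^1\cT=P/p$ is $r\otimes y\mapsto ry^p$, so $\fil^1\cT=J$. The ring $\cT$ is a quotient of $\pi_0\cR_0$, so Construction~\ref{cnstr:rees}(3) gives $\fil^w\cT=J^w$ for all $w\geq0$. Thus $\cT$ is the ordinary extended Rees algebra of $(T,J)$.

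Suppose $J^N=0$. The graded ideals $\bigoplus_uJ^{\max(u,w)}t^{-u}$, for $0\leq w\leq N$, form a finite filtration of $\cT$. Its quotients are the modules $(J^w/J^{w+1})[t]$, generated in weight $w$. Elements of $\cR_0$ of weight $1$ act on these by zero, so $\cR_0$ acts through $(P/p)[t]$. Therefore \eqref{eq:LT} is a finite extension of the complexes
\[\wedge^b\mathcal L\otimes_{P/p}J^w/J^{w+1},\qquad 0\leq w<N,\]
with $J^w/J^{w+1}$ in weight $w$. By Lemma~\ref{lem:forms}, these vanish in weights $\geq b+N$.
\end{proof}

\subsection{Proving crystallinity}

\begin{prop}\label{prop:converge}
For every discrete $P/p$-module $M$, the complex $\widetilde{Q_i}\otimes_{P/p}M$ is convergent. If $J$ is nilpotent, then $\widetilde{C^j_i}$ is convergent.
\end{prop}

\begin{proof}
Write $\mathcal H=\bprism\{i\}/p$. By Lemmas~\ref{lem:built}(2) and~\ref{lem:forms}, the complex $\widetilde{\mathcal H}\otimes M$ is a filtered colimit of stepwise complexes whose piece $\fil^w$ lies in degrees $\geq w$. The same then holds for $\widetilde{\mathcal H}\otimes M$, so it is convergent.

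By Lemmas~\ref{lem:built}(1) and~\ref{lem:forms}, the filtered complex attached to $\N^i\prism/p$ is also convergent after tensoring with $M$. Taking the cofiber proves the claim for $Q_i$.

By Lemma~\ref{lem:built}(1) and (3), the cofiber of $C^j_i\to\mathcal H$ is a finite extension of shifts of the functors $F_*\Omega^b$. If $J$ is nilpotent, these give convergent complexes by Lemma~\ref{lem:frobforms}. Hence so does $C^j_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crys}]
Combine Proposition~\ref{prop:converge} with \eqref{eq:fibers}.
\end{proof}

In view of Lemma~\ref{lem:estimates}, the following statement implies Corollary~\ref{cor:criterion}.

\begin{cor}\label{cor:estimates}
A $p$-torsion free ring $R$ with a flat perfectoid point of finite order satisfies the estimates.
\end{cor}

\begin{proof}
Let $M$ be a discrete $P/p$-module. We apply Lemma~\ref{lem:convergent} to the complexes of Proposition~\ref{prop:converge}. Their fibers at $t=0$ are bounded by \eqref{eq:fibers} and Lemma~\ref{lem:cone}. We obtain
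\[Q_i(R)\otimes_{R/p}M\in\D^{\geq i+1},\qquad C^j_i(R)\otimes_{R/p}P/p\in\D^{\geq j-p+1}.\]
Since $R/p\to P/p$ is faithfully flat, the second statement gives (E2). The first gives (E1) on taking $M=M'\otimes_{R/p}P/p$ for a discrete $R/p$-module $M'$.
\end{proof}

\section{Frobenius neighborhoods of valuation rings}\label{sec:val}

We call a valuation ring \emph{of mixed characteristic} if $p$ is neither zero nor a unit in it.

\subsection{The perfectoid point}

\begin{rec}\label{rec:GR}
For an extension of valuation rings $V\subset V'$, Gabber and Ramero prove that $H^m(L_{V'/V})=0$ for $m<-1$ and that $H^{-1}(L_{V'/V})$ is torsion free \cite[Theorem 6.5.8]{GR}. Over a valuation ring, torsion free modules are flat and all modules have Tor-dimension at most $1$. So $L_{V'/V}$ has Tor-amplitude in $[-1,0]$. Taking $V=\Z_{(p)}$ shows that valuation rings of mixed characteristic are $p$-quasisyntomic.
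\end{rec}

\begin{lem}\label{lem:point}
Let $V$ be a valuation ring of mixed characteristic. Let $\overline V$ be an extension of $V$ to an algebraic closure of its fraction field, and let $P$ be the $p$-adic completion of $\overline V$. Then $V\to P$ is a flat perfectoid point.
\end{lem}

\begin{proof}
The ring $P$ is a $p$-complete, $p$-torsion free valuation ring with $P/p=\overline V/p$. It contains an element $\varpi$ with $\varpi^p=p$, and Frobenius induces an isomorphism $P/\varpi\to P/p$. So $P$ is perfectoid \cite[Lemma 3.10]{BMS1}. The map $V\to\overline V$ is local and injective, hence faithfully flat, and the same follows for $V/p\to P/p$.

The complex $L_{P/V}/p=L_{\overline V/V}/p$ has Tor-amplitude in $[-1,0]$ by Recollection~\ref{rec:GR}. Its $H^0$ vanishes because Frobenius is surjective on $P/p$. So $L_{P/V}[-1]$ is $p$-completely flat, and its $p$-completion $E$ is a $p$-torsion free module \cite[Lemma 4.7]{BMS2}. Every nonzero element of $P$ divides a power of $p$. Hence $E$ is torsion free, and therefore flat.
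\end{proof}

\subsection{Approximate relations over Frobenius}

\begin{ntn}
In this subsection, $V$ is as in Theorem~\ref{thm:order}. We write $K$ for its fraction field and $v$ for its valuation, written additively. Since $V$ is $p$-adically separated, the multiples of $v(p)$ are cofinal in the value group. The formula
\[\nu(x)=\sup\{m/n : m,n\in\Z,\ n>0,\ n\,v(x)\geq m\,v(p)\}\]
therefore defines a real-valued valuation on $K$ with $\nu(p)=1$. It is nonnegative on $V$, and every $x\in K$ with $\nu(x)>0$ lies in $V$. The same formula extends $\nu$ to the ring $P$ of Lemma~\ref{lem:point}. Put
\[\fb=\{x\in V:\nu(x)>1/2\},\]
so that $\fb^2\subset pV\subset\fb$.
\end{ntn}

In characteristic $p$, a finitely generated field over a perfect field has finite degree over its subfield of $p$th powers. The next proposition is an approximate version of this fact.

\begin{prop}\label{prop:siegel}
Let $m>2p^{d+1}$ and $x_1,\dots,x_m\in V$. Then there are $b_1,\dots,b_m\in V$, one of which equals $1$, such that
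\[b_1^px_1+\dots+b_m^px_m\in\fb.\]
\end{prop}

\begin{proof}
Enlarge $\{x_1,\dots,x_m\}$ to a finite set that generates $K$ as a field over $\Q_p$. Let $U_D\subset K$ be the $\Q_p$-span of the monomials of degree at most $D$ in this set. For $D\gg0$, the dimension of $U_D$ is a polynomial of degree $d$ in $D$. So $\dim U_{pD+1}/\dim U_D$ tends to $p^d$, and we may fix $D$ with
\begin{equation}\label{eq:count}
\frac{m}{2p}\dim U_D>\dim U_{pD+1}.
\end{equation}

For a finite dimensional $\Q_p$-subspace $U\subset K$ and a real number $\gamma$, put $U^{\geq\gamma}=\{u\in U:\nu(u)\geq\gamma\}$. The valuation $\nu$ defines a norm on $U$, and $\Q_p$ is complete, so $U^{\geq\gamma}$ is a $\Z_p$-lattice. Moreover $pU^{\geq\gamma}=U^{\geq\gamma+1}$. Hence
\[\dim_{\F_p}U^{\geq\gamma}/U^{\geq\gamma+1}=\dim_{\Q_p}U.\]
Cutting $[0,1)$ into $2p$ equal intervals, we find a $\gamma$ such that $U_D^{\geq\gamma}/U_D^{\geq\gamma+1/(2p)}$ has dimension $s\geq\dim U_D/(2p)$. Choose $e_1,\dots,e_s\in U_D^{\geq\gamma}$ lifting a basis.

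Consider the map
\[\Z^{ms}\to U_{pD+1}^{\geq p\gamma}\big/U_{pD+1}^{\geq p\gamma+1},\qquad
(c_{kl})\mapsto\sum_{k=1}^m\Bigl(\sum_{l=1}^sc_{kl}e_l\Bigr)^px_k.\]
It is additive, because the cross terms of a $p$th power are divisible by $p$. It therefore factors through $\F_p^{ms}$. By \eqref{eq:count}, some $(c_{kl})$ that is nonzero modulo $p$ maps to zero. With $a_k=\sum_lc_{kl}e_l$, this says that
\[\nu\Bigl(\sum_ka_k^px_k\Bigr)\geq p\gamma+1\qquad\text{and}\qquad\min_k\nu(a_k)<\gamma+\frac1{2p}.\]

Choose $k_0$ so that $v(a_{k_0})$ is minimal. Then $\nu(a_{k_0})$ is minimal too, and $b_k=a_k/a_{k_0}$ lies in $V$. Finally,
\[\nu\Bigl(\sum_kb_k^px_k\Bigr)\geq p\gamma+1-p\,\nu(a_{k_0})>\frac12.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
We use the point $V\to P$ of Lemma~\ref{lem:point}. Put $m=2p^{d+1}$ and $\fc=\{y\in P:\nu(y)>1/(2p)\}$. Write $\fb T$ and $\fc T$ for the ideals of $T$ generated by $\fb\otimes1$ and $1\otimes\fc$. They satisfy
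\[(\fb T)^2=0,\qquad(\fc T)^{2p}=0.\]

Let $z_1,\dots,z_N\in J$. We show that their product vanishes. Write each $z_l$ as a finite sum of tensors $x\otimes y$. In $T$ we have $b^px\otimes y=x\otimes by$. So whenever more than $m$ elements $x$ occur in these sums, Proposition~\ref{prop:siegel} lets us eliminate one of them modulo $\fb T$. We thus find $x_1,\dots,x_m\in V$ such that every $z_l$ lies in
\[\sum_{k=1}^mx_k\otimes(P/p)+\fb T.\]

Choose $y_k\in P$ with $y_k^p=x_k$, and put $g_k=x_k\otimes1-1\otimes y_k$. Then $g_k\in J$, and
\[g_k^p=x_k^p\otimes1-1\otimes x_k=0.\]
Modulo $(g_1,\dots,g_m)+\fb T$, each $z_l$ equals $1\otimes c_l$ for some $c_l\in P$. Applying the map $T\to P/p$, which kills $z_l$ and the $g_k$, shows that $c_l^p\in\fb P$. So $c_l\in\fc$.

All the $z_l$ therefore lie in the ideal $(g_1,\dots,g_m)+\fb T+\fc T$. A product of
\[m(p-1)+1+(2p-1)+1=N\]
elements of this ideal is zero.
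\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be a valuation ring. If $p$ is a unit in $V$, there is nothing to prove. If $p=0$ in $V$, then $V$ is Cartier smooth by \cite{GR} and \cite[Appendix]{KST} (see \cite{KM}), and hence $F$-smooth by \cite[Section 4]{BM}.

Suppose that $V$ has mixed characteristic. It is $p$-quasisyntomic by Recollection~\ref{rec:GR}. By Lemma~\ref{lem:estimates}, it suffices to show that its $p$-adic completion $\widehat V$ satisfies the estimates.

The ring $\widehat V$ is a $p$-adically separated valuation ring containing $\Z_p$. It is the filtered union of the valuation rings $\widehat V\cap K$, where $K$ runs over the subfields of its fraction field that are finitely generated over $\Q_p$. Each of these has a flat perfectoid point of finite order by Theorem~\ref{thm:order}. So each satisfies the estimates by Corollary~\ref{cor:estimates}, and so does $\widehat V$ by Lemma~\ref{lem:estimates}.

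The statement for smooth algebras follows because $F$-smoothness is Zariski local and is preserved by polynomial and \'etale extensions \cite[Section 4]{BM}.
\end{proof}

\section{Consequences for \'etale and motivic cohomology}\label{sec:cons}

Each corollary below combines Theorem~\ref{thm:main} with one theorem from the literature. Nothing in the preceding sections depends on these inputs.

\begin{proof}[Proof of Corollary~\ref{cor:etale}]
Bhatt and Mathew prove exactly this description of $\Z/p^n(i)_X$ for every $p$-torsion free $F$-smooth scheme $X$ \cite[Theorem 1.8]{BM}. Our $X$ is $p$-torsion free, and it is $F$-smooth by Theorem~\ref{thm:main}.
\end{proof}

\begin{rmk}\label{rmk:val}
Take $X=\Spec V$. The fiber of the comparison map lies in degrees $\geq i+1$, and this is preserved by global sections. So for every valuation ring $V$ of mixed characteristic, the map
\[H^m(\Spec V,\Z/p^n(i))\to H^m_{\text{\'et}}(V[1/p],\mu_{p^n}^{\otimes i})\]
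is bijective for $m<i$ and injective for $m=i$.
\end{rmk}

\begin{proof}[Proof of Corollary~\ref{cor:cdh}]
Bachmann, Elmanto and Morrow \cite{BEM} prove that $\Z(i)^{\mathrm{cdh}}$ agrees with their $\mathbb A^1$-invariant theory, under a hypothesis on the syntomic cohomology of valuation rings of mixed characteristic. As they observe, the hypothesis holds for $F$-smooth valuation rings, through the comparison in Remark~\ref{rmk:val}. By Theorem~\ref{thm:main} it always holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HLS}]
For $p+c\geq5$, Hahn, Levy and Senger prove this for all affine $p$-torsion free $F$-smooth $p$-adic formal schemes \cite[Theorem 1.7]{HLS}. Our $X$ is locally the $p$-completion of a smooth algebra over a valuation ring, so it is $F$-smooth by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
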